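# Largest antichain and minimal chain partition for random orders in $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ independent uniform points in $[0,1]^d$, ordered coordinatewise. The size $W_n$ of a largest antichain is known to be of order $n^{1-1/d}$. We prove that $W_n/n^{1-1/d}$ converges a.s. to a constant $w_d$ in every dimension, and that $w_d\sim\sqrt{d/e}$ as $d\to\infty$. We also identify the limit of a largest antichain: its empirical distribution converges to the Gaussian copula whose correlations all equal $-1/(d-1)$. To do so, we view a partition into chains as a stream and an antichain as a cutset, and we adapt the compactness method of Cerf and Théret for maximal flows. The method applies to general cones and to nonuniform densities. It also shows that the Greene diagram has a limit shape in every dimension.

## 1. Definitions and main results

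Section 1.1 describes the model and the question. Section 1.2 introduces the continuous objects needed to state the theorems of Section 1.3.

### 1.1. Discrete antichains, chains and streams

Let $d\ge2$ and $\alpha=1-1/d$. Let $C\subset\mathbb R^d$ be a nonempty open convex cone whose closure contains no line. We write $x\prec x'$ if $x'-x\in C$. A *chain* is a set of pairwise comparable points, and an *antichain* is a set of pairwise incomparable points. The *width* of a finite set is the size of its largest antichain. By Dilworth's theorem [11], it is also the minimal number of chains in a partition of the set.

Let $X_1,X_2,\dots$ be independent with density $\rho$, and let $\mathcal X_n=\{X_1,\dots,X_n\}$. We denote by $W_n(B)$ the width of $\mathcal X_n\cap B$, and we set $W_n=W_n(\mathbb R^d)$.

Our main example is the *cube model*, where $C=(0,\infty)^d$ and $\rho$ is uniform on $(0,1)^d$. This is Winkler's random $d$-dimensional order [21], the intersection of $d$ independent uniform linear orders. Brightwell [5] proved that with probability tending to one
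$$\tfrac12\sqrt d-c\ \le\ W_n/n^\alpha\ \le\ 4d. \tag{1.1}$$
For $d=2$ the ratio converges to $2$ [16, 20]. To our knowledge, both the existence of a limit for $d\geq 3$ and the order of growth in $d$ have remained open. We settle these two questions.

We use volume preserving linear coordinates $x=(y,t)\in\mathbb R^{d-1}\times\mathbb R$ in which $e=(0,1)$ belongs to $C$ and $t>0$ on $\overline C\setminus\{0\}$. The direction $e$ is called vertical. In these coordinates
$$C=\{(y,t): t>N(y)\},$$
where $N$ is convex, positively homogeneous, and positive away from $0$. In the cube model we take $y_i=x_i-x_d$ and $t=(x_1+\dots+x_d)/d$, so that $e=(1,\dots,1)$.

Given a finite chain, we join its consecutive points by segments and add a vertical half-line at each end. This gives an oriented *path* $\pi$ whose tangent $\pi'$ lies in $C$. The *stream* of a family of disjoint chains of $\mathcal X_n$ is the vector measure $\vec\mu_n$ defined by
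$$\int\psi\,d\vec\mu_n=\frac1{n^{\alpha}}\sum_\pi\int\psi(\pi(s))\,\pi'(s)\,ds .$$
We call it a *minimal stream* if the family is a partition of $\mathcal X_n$ into $W_n$ chains.

Finally, let $a_n(h)$ be the largest size of a union of $h$ antichains of $\mathcal X_n$. The numbers $a_n(h)-a_n(h-1)$ are the column lengths of a Young diagram with $n$ cells, the *Greene diagram* (see Section 2.2). Its first column has length $W_n$. In the cube model with $d=2$, it is the Robinson–Schensted shape of a uniform permutation.

### 1.2. The limiting objects

Let $C^*$ be the set of linear forms that are nonnegative on $C$. For $p\in\mathbb R^{d-1}$ we put
$$\ell_p(y,t)=t-p\cdot y,\qquad H_p=\ker\ell_p,\qquad K=\{p:\ell_p\in C^*\}.$$
The set $K$ is a compact convex neighborhood of $0$. In Section 2.3 we define a function $\nu:K\to[0,\infty)$. Informally, $\nu(p)$ is the largest number of points per unit area in an antichain that follows $H_p$, in a Poisson process of intensity one.

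A *cutset* is a function $u:\mathbb R^{d-1}\to\mathbb R$ whose graph is an antichain, that is, $u(y')-u(y)\le N(y'-y)$ for all $y,y'$. It is Lipschitz, and $\nabla u\in K$ wherever the gradient exists. We define a measure $m_u$ on its graph, and its capacity, by
$$\int\psi\,dm_u=\int(\psi\rho^\alpha)(y,u(y))\,\nu(\nabla u(y))\,dy,\qquad \operatorname{cap}(u)=m_u(\mathbb R^d).$$

A *stream* is a Radon measure $\vec\mu$ with values in $\overline C$, supported in $B\times\mathbb R$ for some compact $B$, such that $\operatorname{div}\vec\mu=0$ as a distribution. The image of its vertical component $\ell_0(\vec\mu)$ under $(y,t)\mapsto t$ then has zero derivative. It is therefore a constant times Lebesgue measure, and we call this constant $\operatorname{flow}(\vec\mu)$. The stream of a family of $k$ chains has flow $k/n^\alpha$.

A stream is *admissible* if it satisfies the *covering constraint*
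$$\forall p\in K\qquad \ell_p(\vec\mu)\ \ge\ \nu(p)\,\rho^\alpha\,dx\quad\text{as measures}. \tag{1.2}$$
The two continuous problems are
$$\phi^a=\sup\{\operatorname{cap}(u):u\text{ a cutset}\},\qquad \phi^b=\inf\{\operatorname{flow}(\vec\mu):\vec\mu\text{ admissible}\}.$$
Their sets of solutions are denoted by $\Sigma^a$ and $\Sigma^b$.

### 1.3. Main results

The following hypothesis is in force throughout. It covers the cube model and all continuous densities with compact support.

**Hypothesis (H).** *We have $\rho=f\mathbf 1_\Omega$, where $f\geq0$ is continuous on $\mathbb R^d$ and $\Omega=(x^-+C)\cap(x^+-C)$ for some $x^-\prec x^+$.*

**Theorem 1.1 (Law of large numbers for the minimal streams).** *Almost surely, every sequence $(\vec\mu_n)$ of minimal streams is relatively compact for vague convergence, and its limit points belong to $\Sigma^b$.*

**Theorem 1.2 (Law of large numbers for the largest antichains).** *Almost surely, for every sequence of antichains $S_n\subset\mathcal X_n$ of size $W_n-o(n^\alpha)$, the sequence $n^{-\alpha}\sum_{x\in S_n}\delta_x$ is weakly relatively compact, and each limit point is $m_u$ for some $u\in\Sigma^a$.*

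**Theorem 1.3 (Law of large numbers for the width).** *The sets $\Sigma^a,\Sigma^b$ are not empty, $\phi^a=\phi^b=:\phi\in(0,\infty)$, and $W_n/n^\alpha\to\phi$ a.s.*

The next statement involves a function $\Psi$ that depends only on $C$ and is defined in Section 7.1. For $s>0$ we set
$$\Lambda(s)=\sup\Big\{\int\Psi\big(\rho(x),dU(x)\big)\,dx\ :\ U:\mathbb R^d\to[0,s]\text{ nondecreasing for }\prec\Big\}.$$

**Theorem 1.4 (Law of large numbers for the Greene diagram).** *Almost surely, $a_n(\lfloor sn^{1/d}\rfloor)/n\to\Lambda(s)$ for all $s>0$. The function $\Lambda$ is concave and $\Lambda'(0^+)=\phi$. Wherever $\Lambda'(s)$ exists, it is the limit of $n^{-\alpha}$ times the length of column $\lceil sn^{1/d}\rceil$.*

In the cube model we can solve the continuous problem. Let $\Phi$ be the standard normal distribution function.

**Theorem 1.5 (The cube model).** *In the cube model, the following statements hold for every $d\ge2$.*

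(i) *$W_n/n^{1-1/d}$ converges a.s. to*
$$w_d=\nu(0)\,\sqrt d\,\Big(\frac d{d-1}\Big)^{(d-1)/2}.$$

(ii) *Almost surely, for all antichains $S_n\subset\mathcal X_n$ of size $W_n-o(n^\alpha)$, the uniform distribution on $S_n$ converges weakly to the law of $(\Phi(Z_1),\dots,\Phi(Z_d))$. Here $Z$ is a centered Gaussian vector with variances $1$ and covariances $-1/(d-1)$.*

(iii) *There are absolute constants $c,c'>0$ such that*
$$1+c\,\frac{\log d}d\ \le\ \frac{w_d}{\sqrt{d/e}}\ \le\ 1+c'\,\frac{\log d}d .$$

**Remark 1.** The limit in (ii) is carried by the surface $\sum_i\Phi^{-1}(x_i)=0$. For $d\ge3$ this is not the middle section $\sum_ix_i=d/2$, which Sperner theory might suggest. We do not determine the exact value of $\nu(0)$ for any fixed $d\ge3$.

**Remark 2.** For the light cone $C=\{t>|y|\}$, formula (2.4) gives $\nu(p)=\nu(0)\sqrt{1-|p|^2}$. Then $\operatorname{cap}(u)$ is $\nu(0)$ times the volume of the graph of $u$ for the Lorentzian metric $\rho^{2/d}(|dy|^2-dt^2)$. Thus the largest antichains of a causal set sprinkled in such a conformally flat spacetime converge to the slices of maximal volume.

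## 2. Background

We write $|B|$ for the Lebesgue measure of $B$ in the relevant dimension, and $\#S$ for the cardinality of $S$. The letter $c$ denotes positive constants that may change from line to line.

### 2.1. Geometric tools

Every nonempty antichain $S$ lies on the graph of a cutset, namely
$$u(y)=\inf_{(y',t')\in S}\big(t'+N(y-y')\big). \tag{2.1}$$

If $p$ is interior to $K$, then $\ell_p(x)\ge c|x|$ on $\overline C$. If $p\in\partial K$, then $\ell_p$ vanishes at some nonzero vector of $\overline C$.

Let $p$ be interior to $K$, and let $A\subset\mathbb R^{d-1}$ be an open parallelepiped. The *domain of dependence* $\mathcal D(A,p)$ is the set of points $x$ such that every line through $x$ with direction in $\overline C$ meets $H_p$ above $A$. Explicitly,
$$\mathcal D(A,p)=\{x=(y,t): y-\ell_p(x)\,\Gamma_p\subset A\},$$
where $\Gamma_p$ is the projection on $\mathbb R^{d-1}$ of $\overline C\cap\{\ell_p=1\}$, a compact neighborhood of $0$. This set is open and bounded, and $\mathcal D(LA,p)=L\mathcal D(A,p)$. By considering the line through two comparable points, we obtain two properties.

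- **(D1)** If $A\cap A'=\varnothing$, any point of $\mathcal D(A,p)$ and any point of $\mathcal D(A',p)$ are distinct and incomparable.
- **(D2)** A path that meets $\mathcal D(A,p)$ crosses $H_p$ above $A$.

We also use the following theorem [9]: a real function on $\mathbb R^d$ that is nondecreasing in each coordinate is Fréchet differentiable a.e. By choosing a basis inside $C$, we may apply it to functions that are nondecreasing for $\prec$.

### 2.2. Min-max theorems

Let $b_n(k)$ be the largest size of a union of $k$ chains of $\mathcal X_n$. Greene's theorem [13] states that the sequences $(a_n(h)-a_n(h-1))_{h\ge1}$ and $(b_n(k)-b_n(k-1))_{k\ge1}$ are conjugate partitions of $n$. In particular $a_n$ is concave. If $k$ is the number of rows longer than $h$, then
$$a_n(h)=n-b_n(k)+hk,\qquad k\le W_n. \tag{2.2}$$

Continuous max-flow min-cut theorems are due to Strang [19] and Nozawa [17], among others. A Lorentzian min-flow max-cut theorem, together with its analogy with Dilworth's theorem, appears in the work of Headrick and Hubeny [15]. The equality $\phi^a=\phi^b$ is of this type. We obtain it from the discrete theorem and do not use these results.

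### 2.3. Probabilistic background

Longest chains are well understood. Hammersley's subadditive argument [14] was extended to the cube in any dimension by Bollobás and Winkler [2], who also showed that the limiting constant tends to $e$ as $d\to\infty$. Minkowski space is treated in [1, 6], and nonuniform densities in [7, 10].

For $d=2$ a reflection exchanges chains and antichains, so these works also describe the width. In that dimension the limit of the Greene diagram is due to Logan and Shepp [16] and Vershik and Kerov [20] for the uniform density. Sjöstrand [18] treated general densities, with a variational problem of the same form as $\Lambda$. For $d\ge3$ an antichain resembles a hypersurface and this symmetry is lost. The best bounds that we know there are (1.1).

We need the following concentration inequality.

**Theorem 2.1 (Boucheron, Lugosi and Massart [3]; see [4, Theorem 6.12]).** *Consider a property of finite sets that is inherited by subsets. Given finitely many independent random points, let $Z$ be the largest size of a subset having this property. Then*
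$$\log\mathbb E\,e^{\theta Z}\le(e^\theta-1)\,\mathbb EZ\qquad\text{for all }\theta\in\mathbb R .$$

By binomial approximation and Fatou's lemma, the same bound holds for a Poisson process of finite total intensity. The Chernoff bound and the Borel–Cantelli lemma give the following consequence: if $Z_n$ are such variables and $\mathbb EZ_n=O(n^\beta)$ with $\beta>0$, then
$$(Z_n-\mathbb EZ_n)/n^\beta\to0\quad\text{a.s.} \tag{2.3}$$

Let $\Pi$ be a Poisson process of intensity one. For a bounded Borel set $B$, let $F(B)$ be the expected width of $\Pi\cap B$. Let $F^+(B)$ and $F^-(B)$ be the upper and lower limits of $F(LB)/L^{d-1}$ as $L\to\infty$. The function $F^+$ is monotone and finitely subadditive, and $F^\pm(x+rB)=r^{d-1}F^\pm(B)$.

The next lemma is Brightwell's upper bound [5] up to the constant. We include a short proof.

**Lemma 2.2.** *If $P$ is a parallelepiped spanned by $d$ independent vectors of $\overline C$, then $F^+(P)\le3d\,|P|^\alpha$. In particular $F^+$ is finite on bounded sets.*

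*Proof.* The open cone generated by these vectors is contained in $C$. After a linear change of variables, it suffices to prove $F([0,L]^d)\le3dL^{d-1}$ for the coordinatewise order and integer $L$.

Given an antichain $S$, let $I$ be the set of $z\in\{0,\dots,L-1\}^d$ lying below some point of $S$. It is a down-set. Each of its $L^{d-2}$ planar slices is bounded by a staircase, so there are at most $4^{L^{d-1}}$ possible sets $I$.

Every point of $S$ lies in a cell $z+[0,1)^d$ with $z\in I$ and $z+(1,\dots,1)\notin I$. There is at most one such cell on each diagonal line, hence at most $dL^{d-1}$ in all. Let $Y_I$ be the number of Poisson points in these cells. Then
$$\mathbb E\max_IY_I\le\log\sum_I\mathbb Ee^{Y_I}\le\big(\log4+(e-1)d\big)L^{d-1}\le3dL^{d-1}.\qquad\square$$

For $p$ interior to $K$ we define
$$\nu(p)=\sup_A\frac{F(\mathcal D(A,p))}{|A|},$$
where $A$ ranges over open parallelepipeds. For $p\in\partial K$ we set $\nu(p)=0$.

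**Proposition 2.3.** *The function $\nu$ is lower semicontinuous. If $p$ is interior to $K$, then $0<\nu(p)<\infty$ and $F^\pm(\mathcal D(A,p))=\nu(p)|A|$ for every $A$. If moreover $T$ is linear and volume preserving, $TC=C$ and $\ell_0\circ T=\ell_p/\theta$, then*
$$\nu(p)=\theta\,\nu(0). \tag{2.4}$$

*Proof.* For any $A_0$, the set $LA$ contains $(1-o(1))|LA|/|A_0|$ disjoint translates of $A_0$. By (D1), $F^-(\mathcal D(A,p))\ge|A|\,F(\mathcal D(A_0,p))/|A_0|$. Hence the limit exists and equals $\nu(p)|A|$. It is finite by Lemma 2.2, and positive because $\mathcal D(A,p)$ has positive volume.

A point of $\mathcal D(A,p)$ belongs to $\mathcal D(A,p')$ for $p'$ near $p$. Fatou's lemma thus gives lower semicontinuity.

Finally, $T$ maps $H_p$ onto $H_0$ and divides heights by $\theta$. It therefore maps $\mathcal D(A,p)$ onto some $\mathcal D(A',0)$ with $|A'|=\theta|A|$. It preserves the order and the law of $\Pi$, which proves (2.4). $\square$

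**Lemma 2.4.** *Almost surely, for all compact sets $B$ and all bounded open sets $O\supset B$,*
$$\limsup_n\frac{W_n(B)}{n^\alpha}\le\big(\sup_O\rho\big)^\alpha F^+(O),\qquad \liminf_n\frac{W_n(O)}{n^\alpha}\ge\big(\inf_B\rho\big)^\alpha F^-(B).$$

*Proof.* Let $\eta>0$. Outside an event of exponentially small probability, we can place $\mathcal X_n$ between two Poisson processes of intensities $(1\pm\eta)n\rho$. The width is monotone in the set of points and bounded by their number. Rescaling and letting $\eta\to0$, we get
$$\limsup_n\frac{\mathbb EW_n(O)}{n^\alpha}\le\big(\sup_O\rho\big)^\alpha F^+(O),\qquad\liminf_n\frac{\mathbb EW_n(B)}{n^\alpha}\ge\big(\inf_B\rho\big)^\alpha F^-(B).$$
There is a finite union $G$ of closed dyadic cubes with $B\subset G\subset O$. Such unions form a countable family, so (2.3) holds with $\beta=\alpha$ for all the variables $W_n(G)$ simultaneously. $\square$

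In Sections 4 to 6 we fix a realization for which Lemma 2.4 holds and all the $X_i$ lie in $\Omega$. In particular $W_n=O(n^\alpha)$.

## 3. Organization of the proof

The scheme is that of Cerf and Théret [8], who introduced it for maximal flows in first passage percolation. It takes limits of the optimizers of both discrete problems, so that no global competitor has to be constructed.

In Section 4 we show that a limit $\vec\mu$ of minimal streams is admissible. In Section 5 we show that a limit of antichains is dominated by some $m_u$. Along a subsequence, this gives
$$\operatorname{flow}(\vec\mu)=\lim W_n/n^\alpha\le\operatorname{cap}(u).$$
In Section 6 we prove the reverse inequality for all admissible streams and all cutsets, and Theorems 1.1 to 1.3 follow.

There are two differences with [8]. Our streams are bounded from below, so their limits may be singular. Our cutsets obey a slope constraint, and the extreme slopes $p\in\partial K$ need a separate estimate.

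Section 7 applies the same scheme to (2.2). In Section 8 we solve the continuous problem in the cube and estimate $\nu(0)$ in large dimension.

## 4. Study of minimal streams

### 4.1. Compactness

**Proposition 4.1.** *Let $\vec\mu_n$ be the stream of a family of at most $W_n$ disjoint chains of $\mathcal X_n$. Every subsequence has a further subsequence that converges vaguely to a stream $\vec\mu$, with $\operatorname{flow}(\vec\mu_n)\to\operatorname{flow}(\vec\mu)$.*

*Proof.* The set $\Omega$ is convex and bounded, so all the paths lie in a fixed vertical cylinder with compact base. Since $|x|\le c\,\ell_0(x)$ on $C$, the total variation of $\vec\mu_n$ in $\{|t|\le L\}$ is at most $cLW_n/n^\alpha$. This gives compactness.

The conditions that define a stream pass to vague limits. The flows converge because they are computed with a test function that depends only on $t$ inside the cylinder. $\square$

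### 4.2. Covering constraint

**Proposition 4.2.** *Every vague limit point $\vec\mu$ of a sequence of minimal streams is admissible.*

*Proof.* The idea comes from the proof of the capacity constraint in [8]. We compare the flux through a small flat piece with a local optimal cutset, and then average over the position of the piece.

For $p\in\partial K$, (1.2) only says that $\ell_p(\vec\mu)\ge0$, which is true. Let $p$ be interior to $K$, and let $A$ be an open cube centered at $0$.

*Step 1: From antichains to crossings.* Let $N_n(x)$ be the number of paths that meet $x+\{(y,p\cdot y):y\in A\}$. The points of an antichain of $\mathcal X_n$ belong to distinct chains of the partition. By (D2), $N_n(x)\ge W_n(x+\mathcal D(A,p))$.

For $\theta<1$, the closure of $\mathcal D(\theta A,p)$ is contained in $\mathcal D(A,p)$. We apply Lemma 2.4 and Proposition 2.3, and let $\theta\to1$. For every $x$ we obtain
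$$\liminf_n\frac{N_n(x)}{n^\alpha}\ \ge\ \nu(p)\,|A|\inf_{x+\mathcal D(A,p)}\rho^\alpha. \tag{4.1}$$

*Step 2: From crossings to the stream.* Let $\psi\ge0$ be continuous with compact support, and put
$$\psi_A(x)=\frac1{|A|}\int_A\psi\big(x-(y,p\cdot y)\big)\,dy.$$
For each path $\pi$, the map $(s,y)\mapsto\pi(s)-(y,p\cdot y)$ is injective and has Jacobian $\ell_p(\pi'(s))$. Hence
$$\int\psi_A\,d\ell_p(\vec\mu_n)=\frac1{n^\alpha|A|}\int\psi(x)N_n(x)\,dx .$$

*Step 3: Conclusion.* By (4.1) and Fatou's lemma,
$$\int\psi_A\,d\ell_p(\vec\mu)\ge\nu(p)\int\psi(x)\inf_{x+\mathcal D(A,p)}\rho^\alpha\,dx.$$
Let $A$ shrink to $0$. Then $\psi_A\to\psi$ uniformly, with supports in a fixed compact set. The infimum tends to $\rho(x)^\alpha$ because $\rho$ is lower semicontinuous. This proves (1.2). $\square$

## 5. Study of largest antichains

### 5.1. Compactness

Let $S_n\subset\mathcal X_n$ be nonempty antichains, let $m_n=n^{-\alpha}\sum_{x\in S_n}\delta_x$, and let $u_n$ be the cutset given by (2.1). The functions $u_n$ are uniformly Lipschitz and their graphs meet $\Omega$. The measures $m_n$ have bounded mass and are carried by $\Omega$.

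From any subsequence we can therefore extract a further one along which $u_n$ converges locally uniformly to a cutset $u$, and $m_n$ converges weakly to a measure $m$.

### 5.2. Upper bound on the limit

**Proposition 5.1.** *With this notation, $m\le m_u$.*

*Proof.* The graph of $u$ is almost flat near almost every point. An almost flat piece fits in a domain of dependence if its slope is interior to $K$, and it carries few points otherwise.

*Step 1: Localization.* For $y\in\mathbb R^{d-1}$, let $Q$ be the half-open dyadic cube of side $r=2^{-k}$ that contains $y$. We define
$$B_k(y)=\{(y',t'):y'\in\overline Q,\ |t'-u(y')|\le r^2\},\qquad D_k(y)=\frac1{r^{d-1}}\limsup_n\frac{W_n(B_k(y))}{n^\alpha}.$$
The set $B_k(y)$ has diameter at most $cr$. By Lemmas 2.2 and 2.4, the functions $D_k$ are uniformly bounded. They vanish outside a fixed bounded set.

For fixed $k$ and large $n$ in the subsequence, the points of $S_n$ above $Q$ lie in $B_k(y)$. Thus for every continuous $\psi\ge0$,
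$$\int\psi\,dm\le\int\big(\max_{B_k(y)}\psi\big)\,D_k(y)\,dy. \tag{5.1}$$

Let $\bar\rho=f\mathbf 1_{\overline\Omega}$. Suppose that $u$ is differentiable at $y$, and put $x=(y,u(y))$ and $p=\nabla u(y)$. We claim that
$$\limsup_kD_k(y)\le\bar\rho(x)^\alpha\,\nu(p). \tag{5.2}$$
Fix $\delta\in(0,1)$. For $k$ large, $|\ell_p(x'-x)|\le\delta r$ for all $x'\in B_k(y)$. In the next two steps, constants may depend on $p$ but not on $\delta$ or $k$.

*Step 2: Interior slopes.* If $p$ is interior to $K$, then $B_k(y)\subset x+\mathcal D(A,p)$, where $A$ is the open cube of side $(1+c\delta)r$ concentric with $Q-y$. Lemma 2.4 and Proposition 2.3 give
$$\limsup_kD_k(y)\le\bar\rho(x)^\alpha\nu(p)(1+c\delta)^{d-1}.$$
Letting $\delta\to0$ proves (5.2).

*Step 3: Extreme slopes.* Let $p\in\partial K$. Choose $z_0\in\overline C\setminus\{0\}$ with $\ell_p(z_0)=0$, and complete it into a basis with vectors $z_1,\dots,z_{d-1}\in C$. Let $P$ be the parallelepiped spanned by
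$$z_0,\quad z_0+\delta z_1,\quad\dots,\quad z_0+\delta z_{d-1}.$$
Its volume is $c\delta^{d-1}$, its diameter is at most $c$, and $\ell_p$ varies by at most $c\delta$ on it.

Tile $\mathbb R^d$ by translates of $P$. The tiles that meet the slab $O=\{|y'|_\infty<2,\ |\ell_p|<2\delta\}$ have total volume at most $c\delta$, so there are at most $c\delta^{2-d}$ of them. By Lemma 2.2,
$$F^+(O)\le c\,\delta^{2-d}\,\delta^{(d-1)\alpha}=c\,\delta^{1/d}.$$
Since $B_k(y)\subset x+rO$, Lemma 2.4 gives $\limsup_kD_k(y)\le c\delta^{1/d}$. This proves (5.2) in this case too.

*Step 4: Conclusion.* By (5.1), (5.2) and the reverse Fatou lemma,
$$\int\psi\,dm\le\int(\psi\bar\rho^{\,\alpha})(y,u(y))\,\nu(\nabla u(y))\,dy.$$
It remains to replace $\bar\rho$ by $\rho$. Write $x^\pm=(y^\pm,t^\pm)$. The set $\partial\Omega$ is covered by the graphs of the functions $t^-+N(y-y^-)$ and $t^+-N(y^+-y)$, whose gradients lie a.e. in $\partial K$. Two Lipschitz functions have the same gradient a.e. on the set where they agree. Hence $\nu(\nabla u(y))=0$ for a.e. $y$ such that $(y,u(y))\in\partial\Omega$. $\square$

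## 6. Continuous Dilworth theorem

### 6.1. Comparison of streams with cutsets

**Lemma 6.1.** *If $\vec\mu$ is an admissible stream and $u$ is a cutset, then $\operatorname{cap}(u)\le\operatorname{flow}(\vec\mu)$.*

*Proof.* Let $\zeta_\delta$ be a standard mollifier and let $\vec\sigma_\delta=\vec\mu*\zeta_\delta$. This field is smooth, divergence free, and supported in a vertical cylinder with compact base. Its flux through any horizontal hyperplane is $\operatorname{flow}(\vec\mu)$. By the Gauss–Green theorem and (1.2),
$$\operatorname{flow}(\vec\mu)=\int\ell_{\nabla u(y)}\big(\vec\sigma_\delta(y,u(y))\big)\,dy\ \ge\int\nu(\nabla u(y))\,(\rho^\alpha*\zeta_\delta)(y,u(y))\,dy .$$
We let $\delta\to0$, using Fatou's lemma and the lower semicontinuity of $\rho$. $\square$

### 6.2. End of the proofs of Theorems 1.1, 1.2 and 1.3

By Lemma 2.4, applied where $\rho$ is bounded below, $\liminf W_n/n^\alpha>0$. Let $\vec\mu_n$ be minimal streams and let $S_n$ be antichains of size $W_n-o(n^\alpha)$. From any subsequence, extract a further one along which $\vec\mu_n\to\vec\mu$, $u_n\to u$ and $m_n\to m$. Propositions 4.1, 4.2 and 5.1 and Lemma 6.1 give
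$$\operatorname{flow}(\vec\mu)=\lim\frac{W_n}{n^\alpha}=m(\mathbb R^d)\le\operatorname{cap}(u)\le\phi^a\le\phi^b\le\operatorname{flow}(\vec\mu).$$
All these numbers are therefore equal, positive and finite. Thus $\vec\mu\in\Sigma^b$ and $u\in\Sigma^a$. Since $m\le m_u$ and the masses agree, $m=m_u$. The limit of $W_n/n^\alpha$ does not depend on the subsequence, so the whole sequence converges. $\square$

## 7. Study of the Greene diagram

### 7.1. The local problem

Let $\ell$ be interior to $C^*$, and let $Q\subset\mathbb R^d$ be an open cube with sides parallel to the axes. We say that a set $S\subset Q$ is *$\ell$-sparse in $Q$* if
$$j\le\ell(z'-z)\quad\text{whenever}\quad z\prec x_1\prec\dots\prec x_j\prec z',\quad x_i\in S,\quad z,z'\notin Q.$$
This property is inherited by subsets.

If $S_i$ is $\ell$-sparse in $Q_i$, for disjoint cubes $Q_i\subset Q$, then $\bigcup S_i$ is $\ell$-sparse in $Q$. Indeed, the segment between two consecutive points of a chain that lie in different cubes contains a point outside all the $Q_i$. We cut the chain at these points and add the inequalities.

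Consider the expected largest size of an $\ell$-sparse subset of a Poisson process of intensity $\lambda$ in $Q$. It is superadditive and translation invariant in $Q$. Divided by $|Q|$, it therefore converges to a limit $\Psi_0(\lambda,\ell)\le\lambda$ as $|Q|\to\infty$.

The function $\Psi_0$ is nondecreasing and $1$-Lipschitz in $\lambda$, since an extra point increases the optimum by at most one. It does not decrease when an element of $C^*$ is added to $\ell$. By scaling, $\Psi_0(\lambda,\ell)=\lambda\Psi_0(1,\lambda^{-1/d}\ell)$. For $\ell\in C^*$ we define
$$\Psi(\lambda,\ell)=\inf\{\Psi_0(\lambda,\ell'):\ \ell'\text{ rational},\ \ell'-\ell\text{ interior to }C^*\}.$$

Let $T_n(Q,\ell)$ be the largest size of a subset of $\mathcal X_n$ that is $n^{1/d}\ell$-sparse in $Q$. We use (2.3) with $\beta=1$ and the Poisson comparison in the proof of Lemma 2.4. Almost surely, for all rational $Q$ and $\ell$,
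$$\Psi_0\big(\inf_Q\rho,\ell\big)\le\liminf_n\frac{T_n(Q,\ell)}{n|Q|}\le\limsup_n\frac{T_n(Q,\ell)}{n|Q|}\le\Psi_0\big(\sup_Q\rho,\ell\big). \tag{7.1}$$

### 7.2. Proof of Theorem 1.4

We fix a realization for which (7.1) and Lemma 2.4 hold and the empirical measure of $\mathcal X_n$ converges to $\rho\,dx$. Let $s>0$ and $h=\lfloor sn^{1/d}\rfloor$, and let $S_n$ be a largest union of $h$ antichains.

With $k$ as in (2.2), choose $k$ disjoint chains covering $b_n(k)$ points. Let $\vec\mu_n$ be their stream and let $R_n$ be the set of uncovered points. Then
$$\frac{\#S_n}n=\frac{\#R_n}n+\frac h{n^{1/d}}\operatorname{flow}(\vec\mu_n). \tag{7.2}$$
From any subsequence we extract a further one along which
$$\vec\mu_n\to\vec\mu,\qquad\frac1n\sum_{x\in S_n}\delta_x\to g\,dx,\qquad\frac1n\sum_{x\in R_n}\delta_x\to q\,dx,$$
where $g,q\le\rho$. Let $\vec\sigma$ be the density of the absolutely continuous part of $\vec\mu$. Note that $\rho$ is continuous a.e.

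*Step 1: Constraint on the stream.* Let $S\subset\mathcal X_n$ be $n^{1/d}\ell$-sparse in $Q$. Each point of $S$ lies in $R_n$ or on a path. We apply the sparseness inequality to each excursion of a path inside $Q$ and obtain
$$T_n(Q,\ell)\le\#(R_n\cap Q)+n\,\ell(\vec\mu_n(Q)).$$
By (7.1), $\int_Qq+\ell(\vec\mu(\overline Q))\ge|Q|\Psi_0(\inf_Q\rho,\ell)$ for rational $Q,\ell$. We differentiate along dyadic cubes and use the definition of $\Psi$. For a.e. $x$,
$$\forall\ell\in C^*\qquad q(x)+\ell(\vec\sigma(x))\ge\Psi(\rho(x),\ell). \tag{7.3}$$

*Step 2: Comparison with monotone functions.* Let $U:\mathbb R^d\to[0,s]$ be nondecreasing. Put $U_\delta=U*\zeta_\delta$ and $\vec\sigma_\delta=\vec\mu*\zeta_\delta$. The function $dU_\delta(\vec\sigma_\delta)=\operatorname{div}(U_\delta\vec\sigma_\delta)$ is nonnegative. Its integral between any two horizontal hyperplanes is at most $s\operatorname{flow}(\vec\mu)$, by the Gauss–Green theorem. It converges a.e. to $dU(\vec\sigma)$. Fatou's lemma and (7.3) give
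$$\Lambda(s)\le\int q+s\operatorname{flow}(\vec\mu). \tag{7.4}$$

*Step 3: Limit of the antichains.* Let $n^{1/d}U_n(x)$ be the size of a longest chain in $\{z\in S_n:z\prec x\text{ or }z=x\}$. Then $U_n$ is nondecreasing with values in $[0,s]$. It increases by at least $n^{-1/d}$ between comparable points of $S_n$.

After a further extraction, $U_n$ converges at all rational points. Define
$$U(x)=\sup\{\lim_nU_n(z):z\prec x,\ z\text{ rational}\}.$$
By monotonicity and compactness, for every $\eta>0$ and every compact set, we have on that set for large $n$
$$U(x-\eta e)-\eta\le U_n(x)\le U(x+\eta e)+\eta. \tag{7.5}$$

Let $x$ be a Lebesgue point of $g$ at which $\rho$ is continuous and $U$ is differentiable, and let $\ell=dU(x)$. Take a rational $\ell'$ with $\ell'-\ell\ge c_0|\cdot|$ on $C$ for some $c_0>0$. Take a rational $\varepsilon>0$ and put $\delta=c_0\varepsilon/3$.

Let $Q$ be a dyadic cube of small side $r$ containing $x$. By (7.5), $|U_n-U(x)-\ell(\cdot-x)|\le\delta r$ on $Q$ for large $n$. Hence a chain $x_1\prec\dots\prec x_j$ in $S_n\cap Q$ satisfies, for large $n$,
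$$j\le n^{1/d}\big(\ell(x_j-x_1)+3\delta r\big).$$
Let $Q'$ be the concentric open cube of side $(1+\varepsilon)r$. If $z\prec x_1$ and $x_j\prec z'$ with $z,z'\notin Q'$, then
$$\ell'(z'-z)\ge\ell(x_j-x_1)+c_0\varepsilon r.$$
Thus $S_n\cap Q$ is $n^{1/d}\ell'$-sparse in $Q'$. By (7.1), $\int_Qg\le|Q'|\Psi_0(\sup_{Q'}\rho,\ell')$. We let $r\to0$, then $\varepsilon\to0$, and take the infimum over $\ell'$. This gives $g(x)\le\Psi(\rho(x),dU(x))$, and therefore $\int g\le\Lambda(s)$.

*Step 4: Convergence.* By (7.2), Step 3 and (7.4),
$$\int q+s\operatorname{flow}(\vec\mu)=\lim\frac{a_n(h)}n=\int g\le\Lambda(s)\le\int q+s\operatorname{flow}(\vec\mu).$$
So the limit is $\Lambda(s)$ along every subsequence. Since $a_n$ is concave, $\Lambda$ is concave, and the rescaled increments of $a_n$ converge to $\Lambda'(s)$ wherever it exists.

*Step 5: The first column.* The inequality $a_n(h)\le hW_n$ gives $\Lambda(s)\le s\phi$.

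For the converse, fix $p$ interior to $K$ and a parallelepiped $A$. Let $\varepsilon$ be so small that $|\ell_p|<1/(2\varepsilon)$ on $\mathcal D(A,p)$. Tile each hyperplane $H_p+(i/\varepsilon)e$, $i\in\mathbb Z$, by translates of $A$. Select a largest antichain of $\Pi$ in each of the corresponding domains of dependence.

By (D1), a chain $x_1\prec\dots\prec x_j$ of selected points uses $j$ distinct values of $i$. Hence $j\le\varepsilon\ell_p(x_j-x_1)+2$. The selected points of a cube $Q$ at distance at least $c/\varepsilon$ from $\partial Q$ are thus $\varepsilon\ell_p$-sparse in $Q$. This shows that $\Psi_0(1,\varepsilon\ell_p)\ge\varepsilon F(\mathcal D(A,p))/|A|$. By scaling and $\Psi\geq\Psi_0$,
$$\liminf_{\varepsilon\to0}\Psi(\lambda,\varepsilon\ell_p)/\varepsilon\ge\lambda^\alpha\nu(p).$$
This bound is trivial for $p\in\partial K$.

Take $u\in\Sigma^a$, $\delta>0$ and $U(y,t)=s\min\big(1,(t-u(y))_+/\delta\big)$. By Fatou's lemma,
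$$\liminf_{s\to0}\frac{\Lambda(s)}s\ge\frac1\delta\int_0^\delta\!\!\int\rho(y,u(y)+t)^\alpha\,\nu(\nabla u(y))\,dy\,dt .$$
As $\delta\to0$, the lower limit of the right side is at least $\operatorname{cap}(u)=\phi$, since $\rho$ is lower semicontinuous. $\square$

## 8. Study of the cube model

### 8.1. The optimal surface

*Proof of Theorem 1.5 (i) and (ii).* The order is unchanged when an increasing map is applied to each coordinate. We choose the map that makes the density Gaussian, because there is then an optimal stream made of parallel lines.

*Step 1: The function $\nu$.* Write $\ell_p(x)=\sum_iv_ix_i$. Then $v_i\ge0$ and $\sum_i v_i=1$, and $p\in\partial K$ exactly when some $v_i$ vanishes. Let $G=(v_1\cdots v_d)^{1/d}$. If $G>0$, we apply (2.4) to the map $Tx=(v_ix_i/G)_i$. In all cases,
$$\nu(p)=\nu(0)\,d\,(v_1\cdots v_d)^{1/d}\le\nu(0), \tag{8.1}$$
where the bound is the inequality of arithmetic and geometric means.

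Let $(n_1,\dots,n_d)$ be the upward Euclidean unit normal to the graph of $u$, in the original coordinates. Since $v_i\,dy=n_i\,d\mathcal H^{d-1}$, we have
$$m_u=d\,\nu(0)\,(n_1\cdots n_d)^{1/d}\,\mathcal H^{d-1}\big|_S,$$
where $S$ is the part of the graph inside $(0,1)^d$.

*Step 2: Gaussian coordinates.* Put $x_i=\Phi(z_i)$ and $\gamma(z)=\prod_i\Phi'(z_i)$. The preimage $S'$ of $S$ is an antichain. By (2.1), it is the part of the graph of some cutset $u'$ above a set $E\subset\mathbb R^{d-1}$. The vector area element transforms by the cofactor matrix, so
$$n_i\,d\mathcal H^{d-1}(x)=\frac{\gamma(z)}{\Phi'(z_i)}\,n_i'\,d\mathcal H^{d-1}(z).$$
The geometric mean of these $d$ factors is $\gamma(z)^\alpha$. Now write $z=(y,t)$. Then $m_u$ is the image of the measure $\gamma(y,u'(y))^\alpha\,\nu(\nabla u'(y))\,dy$ on $E$.

*Step 3: Optimization.* We have $\gamma(y,t)=\gamma(y,0)\exp(-dt^2/2)$. Together with (8.1), this gives
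$$\operatorname{cap}(u)=\int_E\gamma(y,u'(y))^\alpha\,\nu(\nabla u'(y))\,dy\ \le\ \nu(0)\int_{\mathbb R^{d-1}}\gamma(y,0)^\alpha\,dy. \tag{8.2}$$
The right side is the total flux of the vertical field $\nu(0)\gamma(y,0)^\alpha e$.

Equality holds in (8.2) if and only if $E$ has full measure and $u'=0$. This case occurs: the image of $H_0$ in the cube is an antichain, so it lies on the graph of a cutset. Hence $m_u$ is the same for all $u\in\Sigma^a$, namely the image of $\nu(0)\gamma(y,0)^\alpha dy$.

On $H_0=\{\sum z_i=0\}$ we have $dy=\sqrt d\,d\mathcal H^{d-1}$ and $\gamma^\alpha=(2\pi)^{-(d-1)/2}\exp(-\alpha|z|^2/2)$. The total mass is therefore $\nu(0)\sqrt d\,\alpha^{-(d-1)/2}=w_d$. The normalized measure is the centered Gaussian law with covariances $\alpha^{-1}(\delta_{ij}-1/d)$, which is the law of $Z$. Theorems 1.2 and 1.3 complete the proof. $\square$

### 8.2. Construction of chain partitions

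To bound $\nu(0)$ from above we need partitions into few chains. We obtain them from matchings, as in Fulkerson's proof of Dilworth's theorem [12].

For $h>0$ let $P=\{z\in C:t(z)<h\}$. Its volume is $V=(dh)^d/d!$. Let $\kappa=\mathbf 1_P/V$.

**Lemma 8.1.** *Let $\lambda\geq0$ be bounded with compact support, and let $\lambda'=\lambda*\kappa$. The expected width of a Poisson process of intensity $\lambda$ is at most*
$$\int(\lambda'-\lambda)_+\ +\ 2\Big(\frac{|\{\lambda'>0\}|}V\int\lambda\Big)^{1/2}.$$

*Proof.* Take a Poisson process of intensity one on $\mathbb R^d\times\mathbb R_+$. Its points under the graphs of $\lambda$ and $\lambda'$ project to Poisson processes $\Xi$ and $\Xi'$ of intensities $\lambda$ and $\lambda'$. Give the pair $(x,x')\in\Xi\times\Xi'$ the weight
$$\omega(x,x')=\kappa(x'-x)/\lambda'(x').$$
This weight vanishes unless $x\prec x'$. By the Mecke formula, the expected total weight is $\int\lambda$.

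Let $O(x)=\sum_{x'\in\Xi'}\omega(x,x')$ and $I(x')=\sum_{x\in\Xi}\omega(x,x')$. At fixed points these variables have mean at most $1$, and
$$\operatorname{Var}I(x')=\frac1{V\lambda'(x')},\qquad\operatorname{Var}O(x)=\frac1V\int_{\{\lambda'>0\}}\frac{\kappa(x'-x)}{\lambda'(x')}\,dx'.$$
Thus $\int\lambda\operatorname{Var}O=\int\lambda'\operatorname{Var}I=|\{\lambda'>0\}|/V$. Adding a point at $x$ changes neither $O(x)$ nor $I(x)$, because $\kappa(0)=0$. The Mecke formula and the Cauchy–Schwarz inequality show that each of the sums
$$\sum_{x\in\Xi}(O(x)-1)_+,\qquad\sum_{x'\in\Xi'}(I(x')-1)_+$$
has expectation at most $\big(V^{-1}|\{\lambda'>0\}|\int\lambda\big)^{1/2}$.

We lower the weights, by a total amount at most the sum of these two quantities, until they form a fractional matching between $\Xi$ and $\Xi'$. A bipartite graph has a matching at least as large as any fractional matching. From such a matching, delete the pairs whose second point is not in $\Xi$. Their expected number is at most $\int(\lambda'-\lambda)_+$.

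If $J$ pairs remain, they link the points of $\Xi$ into $\#\Xi-J$ chains. Taking expectations gives the result. $\square$

### 8.3. Large dimension

*Proof of Theorem 1.5 (iii).* Here $c$ denotes absolute constants. We have
$$\sqrt e\,\exp\Big(-\frac1{2d}\Big)\le\Big(\frac d{d-1}\Big)^{(d-1)/2}\le\sqrt e,$$
so by (i) it remains to compare $\nu(0)$ with $1/e$.

*Step 1: Lower bound.* The maximal points of $\Pi\cap\{t<0\}$ form an antichain. A point at depth $\tau$ is maximal with probability $\exp(-(\tau d)^d/d!)$. We count these points in $\mathcal D(LA,0)$ and let $L\to\infty$, which gives
$$\nu(0)\ge\int_0^\infty\exp\Big(-\frac{(\tau d)^d}{d!}\Big)\,d\tau=\frac{(d!)^{1/d}}d\,\Gamma\Big(1+\frac1d\Big).$$
Now $d!\ge\sqrt{2\pi d}\,(d/e)^d$, and $\log\Gamma(1+x)\ge-0.58\,x$ for $x\geq 0$ by convexity. Hence
$$w_d\ge\sqrt{d/e}\ \exp\Big(\frac{\frac12\log(2\pi d)-1.08}d\Big).$$
The exponent is at least $c(\log d)/d$ for all $d\ge2$.

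*Step 2: Splitting into columns.* For the upper bound we may assume that $d$ is large. We split $\Pi$ into vertical columns and apply Lemma 8.1 in each one. Columns with sharp walls would break too many chains, so we use a smooth partition of unity.

Let $\chi_0$ be the convolution of $\mathbf 1_{[-1/2,1/2]}$ with a standard mollifier supported in $[-\frac1{2d},\frac1{2d}]$. Its integer translates sum to $1$, and
$$\|\chi_0\|_1=1,\qquad\|\chi_0'\|_1\le2,\qquad\|\chi_0''\|_1\le cd.$$
Let $R=d^5$ and $\chi(y)=\prod_i\chi_0(y_i/R)$. Then
$$\int\chi=R^{d-1},\qquad\sum_{i,i'}\|\partial_i\partial_{i'}\chi\|_1\le cd^2R^{d-3}. \tag{8.3}$$

Independently for each point $(y,t)\in\Pi$, assign the label $j\in\mathbb Z^{d-1}$ with probability $\chi(y-Rj)$. Let $Z_{j,i}$ be the width of the set of points with label $j$ and height in $[R(i-2),R(i+3)]$. Variables with different labels are independent. Each has the law of the width $Z$ of a Poisson process of intensity
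$$\lambda(y,t)=\chi(y)\,\mathbf 1_{[0,5R]}(t).$$

*Step 3: From antichains to columns.* Let $A=(0,LR)^{d-1}$ with $L$ an integer. The points of $\mathcal D(A,0)$ have labels in $\{0,\dots,L\}^{d-1}$, a set of size $M=(L+1)^{d-1}$.

Place a nonempty antichain of $\Pi\cap\mathcal D(A,0)$ on the graph of a cutset $u$, and put $i_j=\lfloor u(Rj)/R\rfloor$. In the cube model $N(y)=t-\min_ix_i\le2|y|_\infty$, so $|u(y)-u(y')|\le2|y-y'|_\infty$. It follows that the antichain has at most $\sum_jZ_{j,i_j}$ points.

It also follows that $|i_j-i_{j'}|\le2$ for neighboring labels. For fixed $d$ there are therefore $O(L\,5^M)$ possible families $(i_j)$. Theorem 2.1 with $\theta=1/d$ gives
$$F(\mathcal D(A,0))\le d\log\sum_{(i_j)}\mathbb E\exp\Big(\frac1d\sum_jZ_{j,i_j}\Big)\le dM\log5+\Big(1+\frac1d\Big)M\,\mathbb EZ+O(\log L).$$
Dividing by $|A|$ and letting $L\to\infty$, we obtain
$$\nu(0)\le R^{1-d}\Big(d\log5+\Big(1+\frac1d\Big)\mathbb EZ\Big). \tag{8.4}$$

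*Step 4: The width of one column.* We apply Lemma 8.1 with $V=d^{12}$. By Stirling's formula,
$$h=\frac{(d^{12}\,d!)^{1/d}}d=\frac1e+O\Big(\frac{\log d}d\Big),$$
so $h\le1$ for large $d$.

Let $(Y,\tau)$ be uniform in $P$. Then $|Y|_\infty\le d$ and $0<\tau<h$. Moreover $\mathbb E[Y\mid\tau]=0$, because $P$ and $t$ are invariant under permutations of the original coordinates. We compare
$$\lambda'(y,t)=\mathbb E\big[\chi(y-Y)\mathbf 1_{[0,5R]}(t-\tau)\big]\qquad\text{with}\qquad\tilde\lambda(y,t)=\chi(y)\,\mathbb E\big[\mathbf 1_{[0,5R]}(t-\tau)\big].$$
Conditionally on $\tau$, the first-order term in the Taylor expansion of $\chi(y-Y)$ has mean zero. By (8.3),
$$\|\lambda'-\tilde\lambda\|_1\le5R\cdot\frac{d^2}2\cdot cd^2R^{d-3}\le\frac cd\,R^{d-1}.$$
The function $(\tilde\lambda-\lambda)_+$ is at most $\chi(y)\mathbf 1_{[5R,5R+h]}(t)$, so its integral is at most $hR^{d-1}$.

Finally $\int\lambda=5R^d$, and
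$$|\{\lambda'>0\}|\le\big(R(1+1/d)+2d\big)^{d-1}(5R+1)\le cR^d.$$
The second term in Lemma 8.1 is thus at most $cR^d/\sqrt V=cR^{d-1}/d$. Altogether, $\mathbb EZ\le R^{d-1}(h+c/d)$.

*Step 5: Conclusion.* By (8.4), $\nu(0)\le h+c/d\le1/e+c(\log d)/d$. Since $w_d\le\nu(0)\sqrt{ed}$, the upper bound follows. $\square$
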